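\documentclass[12pt, reqno]{amsart}

\usepackage{amssymb, amsmath, amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}

\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{remarks}[lemma]{Remarks}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\kbar}{{\overline{k}}}
\newcommand{\Xbar}{{\overline{X}}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calQ}{{\mathcal Q}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ratto}{\dashrightarrow}
\newcommand{\defi}[1]{\textsf{#1}}

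\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\HH}{H}

\numberwithin{equation}{section}

\title{Diophantine sets over complex function fields and\\ a conjecture of Koll\'ar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be the function field of a complex curve. In 2008, Koll\'ar conjectured that a Diophantine subset of $\C(t)$ has finite complement as soon as it contains a general polynomial of degree $n$ for infinitely many $n$. We prove this conjecture. More generally, we show that a Diophantine subset of $K^r$ that contains a subvariety of small relative codimension in a large Riemann--Roch space must contain all $K$-points of a dense open subset of $\A^r$. It follows that no ring strictly between $\C$ and $K$ is Diophantine; in particular, the local rings of the curve are not existentially definable. The same result shows that, over projective space, rational curves suffice as test curves in the converse theorem of Graber, Harris, Mazur and Starr.
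\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Let $B$ be a smooth projective connected curve over $\C$, and let $K := \C(B)$ be its function field. A set $D \subset K^r$ is \defi{Diophantine} if $D = x(W(K))$ for some $K$-scheme $W$ of finite type and some morphism $x\colon W \to \A^r_K$. Equivalently, $D$ is defined by an existential formula with parameters in $K$.

Over a global field there are many Diophantine sets. For instance, Pheidas's negative solution of Hilbert's tenth problem over $\F_q(t)$, for odd $q$, uses a Diophantine definition of a valuation ring~\cite{Pheidas}, and Poonen showed that the nonsquares of a number field form a Diophantine set~\cite{Poonen}. Much less is known over $K$. Hilbert's tenth problem is undecidable over $\R(t)$~\cite{Denef} and over $\C(t_1,t_2)$~\cite{KimRoush}, but it is open over $\C(t)$. Koll\'ar proved that $\C[t]$ is not Diophantine in $\C(t)$, and he predicted that no system of equations can separate the polynomials from infinitely many other rational functions.

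\begin{conj}[Koll\'ar~\cite{Kollar-Diophantine}]\label{conj:Kollar}
Let $D \subset \C(t)$ be a Diophantine set. Suppose that, for infinitely many $n$, the set $D$ contains a nonempty Zariski open subset of the space of polynomials of degree at most $n$. Then $\C(t) \setminus D$ is finite.
\end{conj}

There is one evident source of large Diophantine sets. Following~\cite{GHMS}, a \defi{pseudo-section} of $x\colon W \to \A^r_K$ is an integral locally closed subscheme $Z \subset W$ that dominates $\A^r_K$ with rationally connected generic fiber. If $x$ has a pseudo-section, then the theorem of Graber, Harris and Starr~\cite{GHS} lifts every sufficiently general point of $K^r$ to $W(K)$. We prove that there is no other source. For an effective divisor $E$ on $B$, write
\[
L(E) := \{ f \in K^\times : \divv(f) + E \geq 0\} \cup \{0\},
\]
and regard this vector space as an affine space over $\C$.

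\begin{theorem}\label{thm:Main}
For every positive integer $d$ there is a constant $\eps = \eps(d) > 0$ with the following property. Let $1 \leq r \leq d$, let $W$ be a $K$-scheme of finite type and of dimension at most $d$, and let $x\colon W \to \A^r_K$ be a morphism. Suppose that, for some effective divisor $E$ on $B$, the set $x(W(K))$ contains all complex points of an irreducible locally closed subvariety $V \subset L(E)^r$ with
\[
\dim V > (r - \eps)\deg E + d.
\]
Then $x$ has a pseudo-section, and $x(W(K)) \supset U(K)$ for some dense open subset $U \subset \A^r_K$.
\end{theorem}

\begin{cor}\label{cor:Kollar}
Conjecture~\ref{conj:Kollar} is true. Moreover, if $D = x(W(K))$ with $\dim W \leq d$, then it is enough that its hypothesis hold for a single $n \geq d/\eps(d)$.
\end{cor}

\begin{remarks}\hfill
\begin{enumerate}
\item[(i)] The constant $\eps$ depends neither on $B$ nor on the degrees of the equations of $W$. We do not compute it.
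\item[(ii)] Some restriction on the codimension of $V$ is needed: the squares in $\C(t)$ form a Diophantine set with infinite complement, and this set contains a family of dimension $\lfloor n/2\rfloor + 1$ of polynomials of degree at most $n$.
\end{enumerate}
\end{remarks}

Theorem~\ref{thm:Main} places strong limits on existential definitions over $K$.

\begin{theorem}\label{thm:Definability}
Let $K$ be the function field of a complex curve.
\begin{enumerate}
\item If a function $\varphi\colon K^r \to K$ has Diophantine graph, then $\varphi$ agrees with a rational function on the $K$-points of a dense open subset of $\A^r_K$.
\item No ring $R$ with $\C \subsetneq R \subsetneq K$ is Diophantine.
\item For $b \in B$, neither the valuation ring $\OO_{B,b}$ nor its complement in $K$ is Diophantine.
\item For $m \geq 2$, the set of elements of $K$ that are not $m$-th powers is not Diophantine.
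\end{enumerate}
\end{theorem}

\begin{remark}
Part (3) rules out any approach to Hilbert's tenth problem over $\C(t)$ that requires an existential definition of integrality at a point. Our results do not decide that problem, and they do not address definitions with alternating quantifiers. The uncountability of $\C$ is used in Lemma~\ref{lem:Spread}, and we make no claim about $\overline{\Q}(t)$.
\end{remark}

Applying Theorem~\ref{thm:Main} to constant families gives a statement about complex varieties.

\begin{theorem}\label{thm:Converse}
Let $1 \leq r \leq d$, let $X$ be a complex variety of dimension at most $d$, and let $\pi\colon X \to \PP^r$ be a morphism. Suppose that, for some $n \geq d/\eps(d)$, a general morphism $\PP^1 \to \PP^r$ of degree $n$ lifts to a rational map $\PP^1 \ratto X$. Then some subvariety of $X$ dominates $\PP^r$ with rationally connected general fiber.
\end{theorem}

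\subsection{Relation to earlier work}

\subsubsection{Diophantine sets and their poles}
Koll\'ar studied Diophantine subsets of $K$ by deforming and degenerating sections~\cite{Kollar-Diophantine}. He showed that if such a set contains families of unbounded dimension, then the polar divisors of its elements move in large families. This excludes $\C[t]$. It is compatible with a valuation ring, however, since the poles of its elements are arbitrary away from one point. To our knowledge, the case of valuation rings and Conjecture~\ref{conj:Kollar} have remained open. The passage from Diophantine sets to algebraic families of sections in Lemma~\ref{lem:Spread} is taken from Koll\'ar's approach.

\subsubsection{Converse theorems}
Graber, Harris, Mazur and Starr proved that a proper morphism of complex varieties has a pseudo-section if it has a section over every curve in the base, and that it suffices to test a very general member of a suitable family of curves~\cite{GHMS}. Their argument degenerates the test curve to a configuration containing a cycle, so these curves have positive genus. For families of abelian varieties, Graber and Starr showed that rational curves can be used instead~\cite{GraberStarr}. Theorem~\ref{thm:Converse} allows rational test curves for arbitrary fibers.

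\subsubsection{Pseudo-effective thresholds}
The difficulty in Conjecture~\ref{conj:Kollar} is one of uniformity. The lifts of the polynomials of degree $n$ sweep out a subvariety of $W$ that depends on $n$, and only its dimension is bounded. We therefore need a positivity statement for canonical divisors whose constant depends on the dimension alone. We obtain it from the ascending chain conditions of Hacon, McKernan and Xu~\cite{HMX}. The method of controlling a pseudo-effective threshold by applying these conditions on a Mori fiber space is well established; see, for example,~\cite{DHP} and~\cite{DiCerbo}. Such thresholds are also used to study large families of sections in the work of Lehmann, Riedl and Tanimoto~\cite{LRT}.

\subsection{Outline}
In~\S\ref{sec:Gap} we prove that a pencil with non-uniruled members is either birationally trivial or satisfies a uniform positivity bound. In~\S\ref{sec:Sections} we show that this bound leaves no room for a family of sections as large as the one in Theorem~\ref{thm:Main}. The results stated above are deduced in~\S\ref{sec:Proofs}.

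\subsection{Background and notation}\label{ss:Background}
All fields have characteristic $0$. A variety is an integral separated scheme of finite type over a field. For the minimal model program we follow~\cite{KollarMori}. We write $\equiv$ for numerical equivalence, and we abbreviate simple normal crossings, Kawamata log terminal and log canonical to snc, klt and lc. A divisor class is \defi{pseudo-effective} if it is a limit of classes of effective $\Q$-divisors. Such a class has nonnegative degree on the members of an irreducible family of curves that covers a dense subset of the variety.

The algebraic closure of a finitely generated extension of $\C$ is isomorphic to $\C$ as a field. We use this to apply algebraic statements about complex varieties to geometric generic fibers.

\subsubsection{Rationally connected varieties}
We call a variety \defi{rationally connected} if it is geometrically integral and has a smooth projective model that is rationally connected over the algebraic closure. A point is rationally connected and is not uniruled. Uniruledness and rational connectedness are invariant under smooth projective deformation~\cite[IV.1, IV.3]{Kollar-RationalCurves}. We use the following form of the theorem of Graber, Harris and Starr, which incorporates the density theorem of Koll\'ar, Miyaoka and Mori.

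\begin{theorem}[{\cite{GHS}, \cite[IV.6.10]{Kollar-RationalCurves}}]\label{thm:GHS}
The $K$-points of a rationally connected variety over $K$ are Zariski dense.
\end{theorem}

\subsubsection{Rationally connected quotients}\label{ss:MRC}
A dominant morphism of varieties \defi{has non-uniruled fibers} if no irreducible component of its geometric generic fiber is uniruled. We do not require the fibers to be connected. Every dominant morphism $Y \to A$ of varieties factors as
\[
Y \ratto Q \to A,
\]
where $Y \ratto Q$ is dominant with rationally connected generic fiber, and $Q \to A$ has non-uniruled fibers. Indeed, one takes the maximal rationally connected fibration of the generic fiber over its field of constants~\cite[IV.5]{Kollar-RationalCurves}; the base of this fibration is not uniruled by~\cite[Cor.~1.4]{GHS}.

\section{A gap theorem for pencils with non-uniruled members}\label{sec:Gap}

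Let $X = \PP^1 \times T$, and let $\Delta$ and $F$ be two fibers of the first projection. Then $K_X + \tau(\Delta + F)$ is not pseudo-effective for any $\tau < 1$. In this section we show that, among pencils with non-uniruled members, the failure of pseudo-effectivity for one value of $\tau$ close to $1$ already forces a product decomposition.

\begin{theorem}\label{thm:Gap}
For every positive integer $d$ there is a rational number $\eps = \eps(d) \in (0,1)$ with the following property. Let $X$ be a smooth projective complex variety of dimension at most $d$, and let $f\colon X \to \PP^1$ be a surjective morphism with non-uniruled fibers. Assume that $\Delta := f^{-1}(\infty)_{\red}$ is an snc divisor, and let $F$ be a fiber of $f$. If
\[
K_X + (1 - \eps)(\Delta + F)
\]
is not pseudo-effective, then there are a non-uniruled variety $T$ and a rational map $q\colon X \ratto T$ such that $(f,q)\colon X \ratto \PP^1 \times T$ is birational.
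\end{theorem}

\begin{cor}\label{cor:Gap}
Let $k$ be a finitely generated extension of $\C$, let $X$ be a smooth projective $k$-variety, and let $f\colon X \to \PP^1_k$ be a morphism. Suppose that the hypotheses of Theorem~\ref{thm:Gap}, including the failure of pseudo-effectivity, hold on a component of $X_{\kbar}$. Then $k(X) = M(f)$ for a subfield $M \supset k$ over which $f$ is transcendental.
\end{cor}

\begin{proof}
After replacing $k$ by its algebraic closure in $k(X)$, we may assume that $\Xbar := X_{\kbar}$ is integral. Let $q\colon \Xbar \ratto T$ be given by Theorem~\ref{thm:Gap}, and let $\sigma \in \Gal(\kbar/k)$. The general fibers of $q$ are rational curves, and they cover a dense subset of $\Xbar$. Since $T^\sigma$ is not uniruled, the conjugate map $q^\sigma\colon \Xbar \ratto T^\sigma$ contracts them. Hence the subfield $\kbar(T) \subset \kbar(\Xbar)$ is stable under $\Gal(\kbar/k)$. Let $M$ be its field of invariants. By Galois descent, $M \otimes_k \kbar = \kbar(T)$. Thus $M(f) \otimes_k \kbar = \kbar(\Xbar)$, which gives $M(f) = k(X)$.
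\end{proof}

We choose $\eps$ in~\S\ref{ss:Thresholds}, study the relevant Mori fiber spaces in~\S\ref{ss:Mori}, and prove Theorem~\ref{thm:Gap} in~\S\ref{ss:ProofGap}.

\subsection{Thresholds close to $1$}\label{ss:Thresholds}

We need the following special cases of two theorems of Hacon, McKernan and Xu.

\begin{theorem}[{\cite[Thms.~1.1 and~1.5]{HMX}}]\label{thm:HMX}
Fix a positive integer $d$.
\begin{enumerate}
\item The log canonical thresholds of nonzero reduced divisors on $\Q$-factorial klt complex varieties of dimension at most $d$ satisfy the ascending chain condition.
\item Let $I \subset [0,1]$ satisfy the descending chain condition. Then only finitely many elements of $I$ occur as coefficients of projective lc pairs $(G,\Theta)$ of dimension at most $d$ such that $K_G + \Theta \equiv 0$ and all coefficients of $\Theta$ lie in $I$.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:Epsilon}
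For every $d$ there is a rational number $\eps \in (0,1)$ such that the following statements hold in dimension at most $d$.
\begin{enumerate}
\item If $X'$ is $\Q$-factorial, $\Gamma$ is a reduced divisor on $X'$, and $(X', (1-\eps)\Gamma)$ is klt, then $(X',\Gamma)$ is lc.
\item There is no projective lc pair $(G, \tau\Gamma)$ such that $\Gamma$ is reduced and nonzero, $1 - \eps < \tau < 1$, and $K_G + \tau\Gamma \equiv 0$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:HMX}(1), none of the thresholds considered there lies in $[1-\eps,1)$ when $\eps$ is small. This gives (1). If (2) failed for all $\eps$, there would be such pairs with coefficients $\tau_1 < \tau_2 < \cdots$. The set $I = \{\tau_1, \tau_2, \dots\}$ satisfies the descending chain condition, so this contradicts Theorem~\ref{thm:HMX}(2). Both statements therefore hold for all sufficiently small $\eps$.
\end{proof}

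For the rest of the paper, $\eps = \eps(d)$ denotes a number as in Lemma~\ref{lem:Epsilon}.

\subsection{Boundary divisors on Mori fiber spaces}\label{ss:Mori}

Let $X'$ be a $\Q$-factorial projective variety, let $\Gamma$ be a reduced divisor on $X'$, and let $q\colon X' \to T$ be a Mori fiber space for the klt pair $(X', (1-\eps)\Gamma)$. Thus $q$ has connected fibers and relative Picard number $1$, we have $\dim T < \dim X'$, and $-(K_{X'} + (1-\eps)\Gamma)$ is $q$-ample. Let $G$ be a general fiber of $q$. It is a normal projective variety with $K_G = K_{X'}|_G$. The restriction to $G$ of any divisor on $X'$ is numerically a rational multiple of a fixed ample class. In particular, a prime divisor that dominates $T$ restricts to an ample divisor on $G$. We call such a prime divisor \defi{horizontal}.

\begin{prop}\label{prop:Mori}
Assume that $\dim X' \leq d$, that $\Gamma$ has at least two horizontal components, and that one of them is not uniruled. Then $G \cong \PP^1$ and $\Gamma \cdot G = 2$.
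\end{prop}

\begin{proof}
By Lemma~\ref{lem:Epsilon}(1), the pair $(X',\Gamma)$ is lc. Since $G$ is general, the divisor $\Gamma_G := \Gamma|_G$ is reduced and $(G,\Gamma_G)$ is lc. The divisor $\Gamma_G$ is ample, so there is a rational number $\tau > 1 - \eps$ with
\[
K_G + \tau\Gamma_G \equiv 0.
\]
If $\tau < 1$, then $(G,\tau\Gamma_G)$ is lc, which Lemma~\ref{lem:Epsilon}(2) forbids. Hence $\tau \geq 1$.

Suppose that $\dim G \geq 2$. Let $S$ be a horizontal component of $\Gamma$ that is not uniruled, and let $\Sigma$ be the normalization of a component of $S|_G$. The divisor $\tau\Gamma - S$ is effective and has a horizontal component, so
\[
-(K_G + S|_G) \equiv (\tau\Gamma - S)|_G
\]
is ample. By adjunction~\cite[\S4.1]{Kollar-Singularities}, the pullback of $K_G + S|_G$ to $\Sigma$ is $\Q$-linearly equivalent to the sum of $K_\Sigma$ and an effective $\Q$-divisor. It follows that $K_\Sigma$ has negative degree on a general complete intersection curve, which lies in the smooth locus of $\Sigma$. By the criterion of Miyaoka and Mori~\cite{MiyaokaMori}, the variety $\Sigma$ is uniruled. As $G$ varies, the components of $S|_G$ cover a dense subset of $S$. Thus $S$ is uniruled, a contradiction.

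Therefore $G$ is a smooth curve of negative canonical degree, so $G \cong \PP^1$ and $\tau\,(\Gamma\cdot G) = 2$. Since $\tau \geq 1$ and $\Gamma \cdot G \geq 2$, we obtain $\Gamma \cdot G = 2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Gap}}\label{ss:ProofGap}

All fibers of $f$ are linearly equivalent. After adding a constant to $f$, we may therefore assume that $F = f^{-1}(0)$ is smooth and has no uniruled component. The divisor $\Delta + F$ is then reduced and snc, so $(X, (1-\eps)(\Delta+F))$ is klt. For a $\Q$-factorial projective klt pair whose log canonical divisor is not pseudo-effective, some minimal model program ends with a Mori fiber space~\cite[Cor.~1.3.3]{BCHM}. We obtain
\[
X \ratto X' \stackrel{q}{\longrightarrow} T,
\]
where the first map is birational and extracts no divisors. Let $\Delta'$ and $F'$ be the pushforwards of $\Delta$ and $F$, and put $\Gamma := \Delta' + F'$. We are in the situation of~\S\ref{ss:Mori}. As a rational function on $X'$, the function $f$ has divisor of zeros $F'$, and its divisor of poles has support $\Delta'$.

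The general fiber $G$ of $q$ is uniruled. If $f$ were constant on $G$, then a general point of $X$ would lie on a rational curve contained in a fiber of $f$, contrary to our hypothesis. Hence $f|_G$ is nonconstant, so it has both zeros and poles. This means that $F'$ and $\Delta'$ each have a horizontal component. Every component of $F'$ is birational to a component of $F$, and so is not uniruled. Proposition~\ref{prop:Mori} now shows that $G \cong \PP^1$ and
\[
F' \cdot G = \Delta' \cdot G = 1.
\]
Thus $f|_G$ has degree $1$, and $(f,q)\colon X \ratto \PP^1 \times T$ is birational. Finally, $T$ is birational to a general fiber of $f$, so it is not uniruled.
\qed

\section{Bounds on families of sections}\label{sec:Sections}

Let $Q$ be a variety over $K$. A \defi{family of $K$-points} of $Q$ is a rational map $\psi\colon V_K \ratto Q$, where $V$ is a complex variety and $V_K := V \times_\C K$. Since $V(\C)$ is Zariski dense in $V_K$, a general $v \in V(\C)$ gives a point $\psi(v) \in Q(K)$. For example, a morphism $V \to L(E)^r$ defines a family of $K$-points of $\A^r_K$. In this section we show that if such a family is large and lifts to a dense family on $Q$, then $Q$ splits off a factor $\A^r$.

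\begin{theorem}\label{thm:Split}
Let $Q$ be a $K$-variety of dimension $e \leq d$, and let $x = (x_1,\dots,x_r)\colon Q \to \A^r_K$ be a dominant morphism with non-uniruled fibers. Let $E$ be an effective divisor of degree $n$ on $B$, and let $\psi\colon V_K \ratto Q$ be a dominant family of $K$-points. Suppose that $x \circ \psi$ is defined by a morphism $\theta\colon V \to L(E)^r$ with
\begin{equation}\label{eq:Large}
\dim \theta(V) > (r - \eps)n + e.
\end{equation}
Then $K(Q) = M(x_1,\dots,x_r)$ for a subfield $M \supset K$ over which $x_1,\dots,x_r$ are algebraically independent.
\end{theorem}

The proof, given in~\S\ref{ss:ProofSplit}, uses two standard facts. We include their proofs in~\S\ref{ss:Positivity} and~\S\ref{ss:Deformations}.

\subsection{Positivity of relative canonical divisors}\label{ss:Positivity}

A torsion-free coherent sheaf $\calG$ on a smooth projective variety is \defi{weakly positive} if, for every ample divisor $A$ and every positive integer $\alpha$, there is a positive integer $\beta$ such that $(\Sym^{\alpha\beta}\calG)^{\vee\vee} \otimes \OO(\beta A)$ is generically generated by global sections. The following logarithmic form of Viehweg's theorem~\cite{Viehweg} is due to Campana~\cite[Thm.~4.13]{Campana}; see~\cite[Thm.~1.1]{Fujino} for a version that includes this statement.

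\begin{theorem}\label{thm:WeakPositivity}
Let $p\colon \calQ \to P$ be a surjective morphism of smooth projective complex varieties, and let $\Theta$ be a $\Q$-divisor on $\calQ$ with snc support and coefficients in $[0,1]$. If $m$ is a positive integer such that $m\Theta$ is integral, then $p_*\OO_{\calQ}(m(K_{\calQ/P} + \Theta))$ is weakly positive.
\end{theorem}

\begin{lemma}\label{lem:Pseudoeffective}
Let $p$ and $\Theta$ be as in Theorem~\ref{thm:WeakPositivity}, and let $N$ be a nef $\Q$-divisor on $\calQ$. If $K_{\calQ/P} + \Theta + N$ is pseudo-effective on the components of the geometric generic fiber of $p$, then it is pseudo-effective on $\calQ$.
\end{lemma}

\begin{proof}
By flattening and resolution of singularities, as in~\cite[Lemma~7.3]{Viehweg}, there are birational morphisms $\mu\colon \calQ' \to \calQ$ and $P' \to P$ of smooth projective varieties, and a morphism $p'\colon \calQ' \to P'$ lifting $p$, such that every prime divisor on $\calQ'$ whose image in $P'$ has codimension at least $2$ is $\mu$-exceptional. Let $\Theta'$ be the sum of the strict transform of $\Theta$ and the reduced exceptional divisor of $\mu$. We may assume that $\Theta'$ has snc support. Since $(\calQ,\Theta)$ is lc, the divisor $K_{\calQ'} + \Theta' - \mu^*(K_{\calQ} + \Theta)$ is effective.

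Fix ample divisors $A'$ on $\calQ'$ and $A$ on $P'$, and a rational number $\delta > 0$. The divisor $\mu^*N + \delta A'$ is ample, so by Bertini's theorem it is $\Q$-linearly equivalent to an effective $\Q$-divisor $\Xi$ such that $\Theta' + \Xi$ has snc support and coefficients in $[0,1]$. The divisor
\[
D := K_{\calQ'/P'} + \Theta' + \Xi
\]
is big on the generic fiber of $p'$. For sufficiently divisible $m$, the sheaf $\calG := p'_*\OO_{\calQ'}(mD)$ is therefore nonzero, and it is weakly positive by Theorem~\ref{thm:WeakPositivity}.

Given $\alpha$, choose $\beta$ as in the definition of weak positivity. The multiplication map $\Sym^{\alpha\beta}\calG \to p'_*\OO_{\calQ'}(\alpha\beta m D)$ is nonzero at the generic point, and $\calG$ is locally free outside a closed set of codimension at least $2$. Hence $\alpha\beta m D + \beta\, p'^*A$ has a nonzero section outside the preimage of that closed set. The poles of this section are $\mu$-exceptional, so $\mu_*D + \frac{1}{\alpha m}\mu_*p'^*A$ is $\Q$-linearly equivalent to an effective $\Q$-divisor. Letting $\alpha$ tend to infinity, we find that $\mu_*D$ is pseudo-effective. Now
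\[
K_{\calQ/P} + \Theta + N + \delta\mu_*A' \equiv \mu_*D + \mu_*p'^*K_{P'/P},
\]
and $K_{P'/P}$ is effective. The lemma follows on letting $\delta$ tend to $0$.
\end{proof}

\subsection{Covering families of sections}\label{ss:Deformations}

\begin{lemma}\label{lem:Dimension}
Let $\calQ$ be a smooth projective complex variety of dimension $e + 1$ with a morphism to $B$. Let $V$ be a smooth complex variety, and let $\Psi\colon V \times B \to \calQ$ be a dominant morphism over $B$. Then the image of $V$ in the space of sections of $\calQ \to B$ has dimension at most
\[
-K_{\calQ/B} \cdot C + e,
\]
where $C$ is any section in the family.
\end{lemma}

\begin{proof}
The intersection number does not depend on $C$, so we may take $C$ to be the section given by a general point $v \in V$. Its normal bundle $\calN$ has rank $e$ and degree $-K_{\calQ/B}\cdot C$. The tangent space at $C$ to the space of sections is $\HH^0(C,\calN)$. By generic smoothness, the differential of $\Psi$ is surjective at a general point of $\{v\} \times B$. Thus $\calN$ is generically generated by global sections, and there is an injection $\OO_C^{e} \to \calN$. Its cokernel has length $\deg \calN$, so $\dim \HH^0(C,\calN) \leq e + \deg\calN$.
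\end{proof}

\subsection{Proof of Theorem~\ref{thm:Split}}\label{ss:ProofSplit}

We argue by induction on $r$. There is nothing to prove if $r = 0$, so assume that $r \geq 1$.

Let $S \to B$ be the ruled surface obtained from the total space of $\OO_B(E)$ by adding a section at infinity $S_\infty$. We identify its generic fiber with $\PP^1_K$ so that the elements of $L(E)$ are the sections of $S$ that do not meet $S_\infty$. Let $H \subset S$ be the zero section. It is nef, because it is irreducible and $H^2 = n \geq 0$. If $C_0 \subset S$ is the section given by an element of $L(E)$, then
\begin{equation}\label{eq:Ruled}
H \cdot C_0 = n \quad\text{and}\quad -K_{S/B} \cdot C_0 = n.
\end{equation}
Let $P$ be the fiber product over $B$ of $r - 1$ copies of $S$; if $r = 1$, then $P = B$. Choose a smooth projective complex variety $\calQ$ with function field $K(Q)$ on which $(x_1,\dots,x_{r-1})$ and $x_r$ define morphisms
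\[
p\colon \calQ \to P \quad\text{and}\quad f\colon \calQ \to S
\]
over $B$, and on which $\Delta := f^{-1}(S_\infty)_{\red}$ is snc. Put
\[
D := K_{\calQ/P} + (1-\eps)(\Delta + f^*H).
\]

We claim that $D$ is not pseudo-effective. We may assume that $V$ is smooth. The family $\psi$ defines a dominant rational map $V \times B \ratto \calQ$. Its indeterminacy locus has codimension at least $2$, so it does not dominate $V$. After shrinking $V$, which does not change $\dim\theta(V)$, the map is a morphism. Let $C$ be a section in this family. The section $f(C)$ does not meet $S_\infty$, so $\Delta \cdot C = 0$. If $D$ were pseudo-effective, then $D \cdot C \geq 0$, and~\eqref{eq:Ruled} would give
\[
-K_{\calQ/B}\cdot C = -K_{\calQ/P}\cdot C - p^*K_{P/B}\cdot C \leq (1-\eps)n + (r-1)n = (r - \eps)n.
\]
The point $\theta(v)$ is determined by the section of $\calQ$ attached to $v$. Lemma~\ref{lem:Dimension} would therefore imply that $\dim\theta(V) \leq (r-\eps)n + e$, contradicting~\eqref{eq:Large}. This proves the claim.

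Let $X$ be the generic fiber of $p$. It is a smooth projective variety of dimension at most $d$ over $k := K(x_1,\dots,x_{r-1})$, and $f$ restricts to the morphism $x_r\colon X \to \PP^1_k$. This morphism has non-uniruled fibers, since its generic fiber is birational to that of $x$. The restriction of $\Delta$ to $X$ is the reduced fiber over $\infty$, and the restriction of $f^*H$ is the fiber over $0$. By the claim and Lemma~\ref{lem:Pseudoeffective}, the divisor $D$ fails to be pseudo-effective on a component of $X_{\kbar}$. Corollary~\ref{cor:Gap} now gives
\[
K(Q) = M_1(x_r),
\]
where $M_1 \supset K(x_1,\dots,x_{r-1})$ and $x_r$ is transcendental over $M_1$.

Let $Q_1 \to \A^{r-1}_K$ be a model of the extension $M_1/K(x_1,\dots,x_{r-1})$. Then $Q$ is birational to $Q_1 \times \A^1_K$ over $\A^r_K$. Hence $\dim Q_1 = e - 1$, and $Q_1 \to \A^{r-1}_K$ has non-uniruled fibers. The family $\psi$ projects to a dominant family of $K$-points of $Q_1$. Since $\dim L(E) \leq n + 1$, the projection of $\theta(V)$ to $L(E)^{r-1}$ has dimension greater than
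\[
(r-\eps)n + e - (n+1) = (r - 1 - \eps)n + (e - 1).
\]
The induction hypothesis applies to $Q_1$, and the theorem follows.
\qed

\section{Pseudo-sections and Diophantine sets}\label{sec:Proofs}

We now prove the results stated in~\S\ref{s:intro}. In~\S\ref{ss:Spread} we assemble the lifts of individual points into a family. This is combined with Theorem~\ref{thm:Split} in~\S\ref{ss:ProofMain} to prove Theorem~\ref{thm:Main} and Corollary~\ref{cor:Kollar}. Theorems~\ref{thm:Definability} and~\ref{thm:Converse} are proved in~\S\ref{ss:ProofDefinability} and~\S\ref{ss:ProofConverse}.

\subsection{Lifting points in families}\label{ss:Spread}

\begin{lemma}\label{lem:Spread}
Let $W$ be a $K$-scheme of finite type, let $x\colon W \to \A^r_K$ be a morphism, and let $V \subset L(E)^r$ be a locally closed subvariety with $V(\C) \subset x(W(K))$. Then there are a dominant morphism $\theta\colon V' \to V$ of complex varieties and a rational map $\psi\colon V'_K \ratto W$ such that $x \circ \psi$ is the family defined by $\theta$.
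\end{lemma}

\begin{proof}
Replacing $W$ by the disjoint union of the members of a finite affine open cover, we may assume that $W$ is closed in some $\A^N_K$. The elements of $K$ are the complex points of the open subscheme $\calH \subset \Hom(B,\PP^1)$ obtained by removing the constant map $\infty$. This scheme is a countable union of varieties. For $(w,v) \in \calH^N \times V$, the conditions $w \in W(K)$ and $x(w) = v$ say that finitely many rational functions on $B$, depending algebraically on $(w,v)$, vanish identically. They therefore define a countable union of subvarieties of $\calH^N \times V$. By hypothesis, the images of these subvarieties cover $V(\C)$. Since $\C$ is uncountable, one of them dominates $V$. We take it as $V'$, and we let $\psi$ be given by the universal morphism on $\calH \times B$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main}}\label{ss:ProofMain}

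Put $n := \deg E$. Let $\theta$ and $\psi$ be as in Lemma~\ref{lem:Spread}, and let $Y \subset W$ be a dense affine open subset of the closure of the image of $\psi$, with its reduced structure. Then $Y$ is a $K$-variety of dimension at most $d$.

We first check that $x\colon Y \to \A^r_K$ is dominant. If not, there is a nonzero polynomial $g \in K[X_1,\dots,X_r]$ that vanishes on $V(\C)$; choose one of least degree. Some partial derivative $\partial g/\partial X_j$ is nonzero, and by minimality it is nonzero on a dense open subset of $V$. On that subset, the $j$-th coordinate is determined by the others up to finitely many choices. Hence
\[
\dim V \leq (r-1)(n+1) \leq (r-\eps)n + d,
\]
contrary to the hypothesis.

Let $Y \ratto Q \to \A^r_K$ be the factorization of~\S\ref{ss:MRC}. The family $\psi$ induces a dominant family of $K$-points of $Q$, and $\dim Q \leq d$, so Theorem~\ref{thm:Split} applies. Thus $Q$ is birational over $\A^r_K$ to $Q_0 \times \A^r_K$ for some $K$-variety $Q_0$. After shrinking $Y$ and $Q$, we may assume that $Q$ is an open subset of $Q_0 \times \A^r_K$, and that $\rho\colon Y \to Q$ is a smooth surjective morphism all of whose fibers are rationally connected.

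The set $Q(K)$ is nonempty, because $Q$ still carries a dominant family of $K$-points. Choose $(q_0, a) \in Q(K)$, and put
\[
U := \{u \in \A^r_K : (q_0,u) \in Q\} \quad\text{and}\quad Z := \rho^{-1}(\{q_0\} \times U).
\]
The set $U$ is open and contains $a$. The morphism $x\colon Z \to U$ is smooth and surjective with rationally connected fibers, so $Z$ is a pseudo-section. By Theorem~\ref{thm:GHS}, its fiber over each point of $U(K)$ has a $K$-point. Therefore $U(K) \subset x(W(K))$.
\qed

\begin{proof}[Proof of Corollary~\ref{cor:Kollar}]
Take $B = \PP^1$, $r = 1$ and $E = n\cdot\infty$. A nonempty open subset of $L(E)$ has dimension $n + 1$, which exceeds $(1-\eps)n + d$ when $n \geq d/\eps$. Theorem~\ref{thm:Main} applies, and a dense open subset of $\A^1_K$ omits only finitely many elements of $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Definability}}\label{ss:ProofDefinability}

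By the Riemann--Roch theorem, $\dim L(E) - \deg E$ is bounded below independently of $E$. For fixed $d$ and $r$, every nonempty open subset of $L(E)^r$ therefore satisfies the inequality of Theorem~\ref{thm:Main} once $\deg E$ is large.

\smallskip

(1) Write the graph of $\varphi$ as the image of $W(K)$ under a morphism $(x,y)\colon W \to \A^r_K \times \A^1_K$. Then $x(W(K)) = K^r$, so Theorem~\ref{thm:Main} applies to $x$. Let $Z \to U$ be the smooth morphism constructed in its proof. For $u \in U(K)$, the function $y$ takes the value $\varphi(u)$ at every $K$-point of the fiber $Z_u$. These points are dense in $Z_u$ by Theorem~\ref{thm:GHS}, so $y$ is constant on $Z_u$. Such fibers are dense in $Z$, so the relative differential of $y$ over $U$ vanishes. Hence $y|_Z$ is algebraic over $K(U)$. The generic fiber of $Z \to U$ is geometrically integral, so $y|_Z \in K(U)$. This rational function agrees with $\varphi$ at every point of $U(K)$ where it is regular.

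\smallskip

(2) Let $R \subset K$ be a Diophantine subring that properly contains $\C$, and choose $t \in R \setminus \C$. Expanding the equations for $R$ in a basis of $K$ over $\C(t)$ shows that $R \cap \C(t)$ is Diophantine over $\C(t)$. It contains $\C[t]$, so it has finite complement in $\C(t)$ by Corollary~\ref{cor:Kollar}. As it is an additive subgroup, it equals $\C(t)$. Thus $R$ lies between $\C(t)$ and its finite extension $K$, and so $R$ is a field.

Suppose that $R \neq K$, and let $e_1 = 1, e_2, \dots, e_m$ be a basis of $K$ over $R$. The function $\varphi\colon K \to K$ that sends an element to its first coordinate in this basis has Diophantine graph. By (1), it agrees with a rational function outside a finite set. This rational function is zero, because $\varphi$ vanishes on the infinite set $Re_2$. But $\varphi$ is the identity on the infinite set $R$, a contradiction.

\smallskip

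(3) The ring $\OO_{B,b}$ is not Diophantine by (2). Let $\varpi$ be a uniformizer at $b$. A nonzero element $f$ lies in $\OO_{B,b}$ if and only if $(\varpi f)^{-1}$ does not. Hence a Diophantine definition of the complement would give one of $\OO_{B,b}$.

\smallskip

(4) Fix $b \in B$, and let $n$ be a large integer that is not divisible by $m$. The functions in $L(nb)$ with a pole of order exactly $n$ at $b$ form a nonempty open subset, and none of them is an $m$-th power. If the set in question were Diophantine, then by Theorem~\ref{thm:Main} the field $K$ would contain only finitely many $m$-th powers, which is absurd.
\qed

\subsection{Proof of Theorem~\ref{thm:Converse}}\label{ss:ProofConverse}

Let $K = \C(t)$, let $W := \pi^{-1}(\A^r)_K$, and let $x\colon W \to \A^r_K$ be induced by $\pi$. Fix a general polynomial $g_0$ of degree $n$, and let $E$ be its divisor of zeros. For general polynomials $g_1,\dots,g_r$ of degree $n$, the morphism $[g_0 : \dots : g_r]$ lifts to $X$, so $(g_1/g_0, \dots, g_r/g_0)$ lies in $x(W(K))$. Thus $x(W(K))$ contains a nonempty open subset of $L(E)^r$. This subset has dimension
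\[
r(n+1) > (r - \eps)n + d,
\]
so Theorem~\ref{thm:Main} provides a pseudo-section $Z \subset W$. Spread $Z$ out to a subvariety of $X \times \A^1$, where $t$ is the coordinate on the second factor. This subvariety dominates $\PP^r \times \A^1$ with rationally connected general fiber. Its fiber over a general value of $t$ is the required subvariety of $X$.
\qed

\end{document}
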